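\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ve}{\varepsilon}
\newcommand{\oP}{\overline{\Phi}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\data}{\textnormal{\texttt{data}}}
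\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}}

\begin{document}
\title[Gradient estimates for anisotropic problems]{Gradient estimates for anisotropic problems: the exact condition on the energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine for which convex energy densities the nonlinear Calder\'on-Zygmund theory holds. Let $\Phi$ be an even convex function on $\R^n$ satisfying the $\Delta_2$ and $\nabla_2$ conditions, and consider a scalar equation with a monotone operator of growth $\Phi$ and a datum $F$ in divergence form. We show that $\Phi(Du)$ is locally as integrable as $\Phi(F)$, for all finite energy solutions, if and only if for $\lambda\ge1$ the volume of $\{\Phi\le\lambda\}$ is at most $C\lambda$ times the volume of its inscribed ball. For $\Phi(z)=\sum|z_i|^{p_i}$ this means $\sum 1/p_i\le1+n/\max p_i$. If the condition fails, the homogeneous equation has a solution whose energy density is not locally integrable to any power above one. Nevertheless, for every $\Phi$, with no gap condition, the estimates hold for bounded solutions and for the Dirichlet problem in convex domains. A version with $x$-dependence covers anisotropic variable exponents and double phase energies with two modulating coefficients. The proof compares the solution, at each energy level, with the solution of one double obstacle problem built around its Lipschitz truncation.
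\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\noindent Calder\'on-Zygmund theory for equations with non-standard growth has been developed for increasingly general energy densities. Recently Oh and Pandey \cite{OP}, aiming at sharp conditions on the energy, treated the density $a(x)G(|z|)+b(x)H(|z|)$. Like the other densities covered by the theory, it grows at each point at the same rate in all directions. This leaves out the anisotropic energies with which the study of non-standard growth began \cite{Gia,Ma}.

Here we treat general convex densities. The model equation is
\begin{equation}\label{model}
-\dv D_z\Phi(x,Du)=-\dv D_z\Phi(x,F)\quad\text{in }\Omega,
\end{equation}
where $\Omega\subset\R^n$ is open, $n\ge2$, $u$ is scalar and $F:\Omega\to\R^n$ is given. Throughout, $\Phi:\Omega\times\R^n\to[0,\infty)$ is a Carath\'eodory function, $\Phi(x,\cdot)$ is convex, even and positive outside the origin for every $x$, and
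\begin{equation}\label{index}
a^p\Phi(x,z)\le\Phi(x,az)\le a^q\Phi(x,z)\qquad\text{for all }a\ge1,
\end{equation}
with some $1<p\le q<\infty$. No relation between $p$ and $q$ is imposed. We set
\[
K_\lambda(x):=\{z:\Phi(x,z)\le\lambda\},\qquad \oP(x,t):=\max_{|z|\le t}\Phi(x,z),
\]
and denote by $t_\lambda(x)$ the inradius of $K_\lambda(x)$, so that $\oP(x,t_\lambda(x))=\lambda$. For densities independent of $x$, the decisive condition turns out to be
\begin{equation}\label{gap}
\sup_{\lambda\ge1}\frac{|K_\lambda|}{\lambda\,t_\lambda^n}<\infty.
\end{equation}

\begin{remark}\label{rem:ortho}
For $\Phi(z)=\sum_i|z_i|^{p_i}$ and $\lambda\ge1$ we have $|K_\lambda|\approx\lambda^{\sum1/p_i}$ and $t_\lambda\approx\lambda^{1/\max p_i}$. Thus \eqref{gap} becomes
\begin{equation}\label{gaportho}
\sum_{i=1}^n\frac1{p_i}\le1+\frac n{\max_ip_i}.
\end{equation}
\end{remark}

\begin{remark}
Consider the cone function whose gradient lies on $\partial K_\lambda$ and whose support has diameter one. Its energy is comparable to $\lambda t_\lambda^n/|K_\lambda|$. So \eqref{gap} says that carrying a large gradient across a unit distance in this way costs a definite amount of energy.
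\end{remark}

Our aim is to decide when the relation
\begin{equation}\label{CZ}
\Phi(x,F)\in L^\Theta_{\loc}(\Omega)\ \Longrightarrow\ \Phi(x,Du)\in L^\Theta_{\loc}(\Omega)
\end{equation}
holds for $\Theta\in\N$. Here $\N$ is the class of functions $\Theta:[0,\infty)\to[0,\infty)$, positive on $(0,\infty)$, for which there is $s=s(\Theta)\ge1$ with
\begin{equation}\label{Theta}
a^{1+1/s}\Theta(t)\le\Theta(at)\le a^{1+s}\Theta(t)\qquad(a\ge1,\ t\ge0).
\end{equation}
It contains the powers $t^\gamma$, $\gamma>1$, and the Young functions used in \cite{OP}. Relation \eqref{CZ}, at least for powers, is known in the following cases, under suitable assumptions on the coefficients.
\begin{enumerate}
\item[(1)] The $p$-Laplacian, $\Phi=|z|^p$ \cite{Iw}, and Orlicz growth, $\Phi=G(|z|)$ \cite{Ve}.
\item[(2)] Variable exponent: $\Phi=|z|^{p(x)}$ \cite{AM05}.
\item[(3)] Double phase: $\Phi=|z|^p+a(x)|z|^q$ \cite{CM,DM20}.
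\item[(4)] Orlicz double phase, with one or two coefficients \cite{BBO,OP}.
\item[(5)] Generalized Orlicz growth, $\Phi=\varphi(x,|z|)$, for operators that are uniformly elliptic at each point \cite{HLO}.
\end{enumerate}

For anisotropic energies, the existing theory mostly concerns the homogeneous equation. Giaquinta \cite{Gia} and Marcellini \cite{Ma} found unbounded solutions. Sufficient conditions for local boundedness, sharp on those examples, are given in \cite{FS,Ci,HiS,CS}. Lipschitz estimates under $(p,q)$-ellipticity require $q/p$ to be close to one \cite{Ma,BS}, and so do the estimates for non-divergence data in \cite{BM,DM21}. For $\sum|z_i|^{p_i}$, bounded minimizers are Lipschitz if all $p_i\ge2$ \cite{BB} or all $p_i\le2$ \cite{BBL}; see also \cite{LOS}. We know of no earlier proof of \eqref{CZ} for this model with distinct exponents.

The main difficulty is that the comparison method of \cite{CP,AM07} needs a gradient bound for the homogeneous equation in terms of the energy. When \eqref{gap} fails there is no such bound. Boundedness of $u$ does not help directly, since the bound on $u$ is lost under the blow-up at the exit time. We therefore use no interior estimate for the homogeneous equation. At each level $\lambda$ we work in the norm whose unit ball is $K_\lambda$. We take a Lipschitz truncation $v$ of $u$, and the distance $d$ to the good set of this truncation. A De Giorgi iteration, with the functions $v\pm kd$ in place of constant levels, shows that $|u-v|\le d/2$ outside a set of very small energy. We then compare $u$ with the solution of the double obstacle problem with obstacles $v\pm d/2$, whose gradient lies in $K_\lambda$ by a translation argument.

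The separate tools are classical. Lipschitz truncation is taken from \cite{AF}, and Lewis \cite{Le} used it to prove higher integrability. The translation argument goes back to Haar and Rad\'o, and for monotone operators to Hartman and Stampacchia \cite{HaS}. Geometries depending on the level are standard for anisotropic equations, see \cite{DGV}. Integrating level set inequalities follows \cite{AM07}. A single comparison function for each level, obtained by an $L^1$ penalization, is used in \cite{DKM} for second order estimates of $p$-Laplace type equations.

Section~\ref{s2} contains the statements and Section~\ref{s3} the preliminaries. Section~\ref{s4} treats the truncation and the obstacle problem. The central level set estimate is proved in Section~\ref{s5}. Section~\ref{s6} controls its lower order term under conditions of type \eqref{gap}. Section~\ref{s7} completes the proofs and constructs the counterexample.

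\section{Main results}\label{s2}
\noindent We consider the equation
\begin{equation}\label{eq}
-\dv\A(x,Du)=-\dv\B(x,F)\quad\text{in }\Omega.
\end{equation}
The fields $\A,\B:\Omega\times\R^n\to\R^n$ are measurable in $x$ and continuous in $z$. For some $0<\nu\le L$ and all $x,z,\xi$ they satisfy
\begin{equation}\label{str}
\left\{\begin{aligned}
&\langle\A(x,z)-\A(x,\xi),z-\xi\rangle\ge0,\\
&\langle\A(x,z),z\rangle\ge\nu\,\Phi(x,z),\\
&|\langle\A(x,z),\xi\rangle|+|\langle\B(x,z),\xi\rangle|\le L\bigl(\Phi(x,z)+\Phi(x,\xi)\bigr).
\end{aligned}\right.
\end{equation}
Conditions \eqref{index} and \eqref{str} are in force everywhere below, and
\[
\data:=(n,p,q,\nu,L).
\]
We call the problem \emph{autonomous} if $\Phi$ and $\A$ do not depend on $x$.

Let $\Phi(\cdot,F)\in L^1_{\loc}(\Omega)$. A \emph{weak solution} of \eqref{eq} is a function $u\in W^{1,1}_{\loc}(\Omega)$ with $\Phi(\cdot,Du)\in L^1_{\loc}(\Omega)$ such that
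\[
\int_\Omega\langle\A(x,Du)-\B(x,F),D\varphi\rangle\,dx=0
\]
for all $\varphi\in W^{1,1}(\Omega)$ with compact support and $\Phi(\cdot,D\varphi)\in L^1(\Omega)$.

\begin{remark}
If $\Phi$ is differentiable in $z$, then \eqref{model} satisfies \eqref{str} with $\nu=1$ and $L=2^q$. In the autonomous case, mollification and Jensen's inequality show that distributional solutions of locally finite energy are weak solutions.
\end{remark}

The first theorem settles \eqref{CZ} for each autonomous operator.

\begin{theorem}\label{thmA}
Let the problem be autonomous.
\begin{enumerate}
\item[(i)] If \eqref{gap} holds, then \eqref{CZ} holds for every weak solution of \eqref{eq} and every $\Theta\in\N$.
\item[(ii)] If \eqref{gap} fails, then $\dv\A(Du)=0$ has a weak solution in $B_1$ which is unbounded in $B_{3/4}$ and satisfies $\Phi(Du)\notin L^\gamma(B_{3/4})$ for every $\gamma>1$. In particular \eqref{CZ} fails for every $\Theta\in\N$.
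\end{enumerate}
\end{theorem}

By Morrey's embedding, \eqref{gap} is therefore also necessary and sufficient for the local boundedness of all solutions of the homogeneous equation. The next theorem shows that the size of $u$ is the only obstruction. It does not assume \eqref{gap}.

\begin{theorem}\label{thmB}
Let the problem be autonomous, let $u$ be a weak solution of \eqref{eq} and let $\Theta\in\N$. There is $c\equiv c(\data,s(\Theta))$ such that the following hold.
\begin{enumerate}
\item[(i)] For every ball $B_{2R}\Subset\Omega$ and every $u_0\in\R$,
\[
\int_{B_R}\Theta(\Phi(Du))\,dx\le c\int_{B_{2R}}\Theta\Bigl(\oP\Bigl(\frac{|u-u_0|}R\Bigr)\Bigr)dx+c\int_{B_{2R}}\Theta(\Phi(F))\,dx.
\]
In particular \eqref{CZ} holds if $u$ is locally bounded.
\item[(ii)] Let $\Omega$ be convex, possibly unbounded or equal to $\R^n$. Assume that $\Phi(Du)\in L^1(\Omega)$ and that $u=0$ on $\partial\Omega$, in the sense that its extension by zero is in $W^{1,1}_{\loc}(\R^n)$. Then
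\[
\int_\Omega\Theta(\Phi(Du))\,dx\le c\int_\Omega\Theta(\Phi(F))\,dx.
\]
\end{enumerate}
\end{theorem}

For problems depending on $x$ we assume that there is a nonincreasing function $\ell:[1,\infty)\to(0,\infty)$ such that
\begin{equation}\label{gapx}
|K_\lambda(x)|\le\lambda\bigl(\ell(\lambda)\,t_\lambda(x)\bigr)^n\qquad(x\in\Omega,\ \lambda\ge1).
\end{equation}
We also assume continuity at the scale $\ell(\lambda)$: for every $\omega>0$ there are $\tau_0>0$ and $\lambda_*\ge1$ such that
\begin{equation}\label{cont}
\begin{gathered}
|\Phi(x,z)-\Phi(y,z)|+|\langle\A(x,z)-\A(y,z),\xi\rangle|\le\omega\lambda\\
\text{whenever }\lambda\ge\lambda_*,\quad|x-y|\le\tau_0\,\ell(\lambda),\quad z,\xi\in K_\lambda(y).
\end{gathered}
\end{equation}

\begin{theorem}\label{thmC}
Under \eqref{gapx} and \eqref{cont}, relation \eqref{CZ} holds for every weak solution of \eqref{eq} and every $\Theta\in\N$. If moreover $\ell(\lambda)=\ell_0\lambda^{-\varsigma/n}$ with $\varsigma\in(0,1]$, then
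\begin{multline}\label{estC}
\fint_{B_R}\Theta(\Phi(x,Du))\,dx\le c\,\Theta\biggl(\Bigl(1+\fint_{B_{2R}}\Phi(x,Du)\,dx\Bigr)^{1/\varsigma}\biggr)\\
+c\fint_{B_{2R}}\Theta(\Phi(x,F))\,dx
\end{multline}
for all balls $B_{2R}\Subset\Omega$ with $\int_{B_{2R}}\Phi(x,Du)\,dx\le c_*$. The positive constants $c$ and $c_*$ depend only on $\data$, $s(\Theta)$, $\ell_0$, $\varsigma$ and the map $\omega\mapsto(\tau_0,\lambda_*)$.
\end{theorem}

\begin{corollary}\label{cor}
Relation \eqref{CZ} holds for all weak solutions and all $\Theta\in\N$ in each of the following cases.
\begin{enumerate}
\item[(1)] The problem is autonomous, $\Phi(z)=\sum|z_i|^{p_i}$ and \eqref{gaportho} holds. Condition \eqref{gaportho} is also necessary.
\item[(2)] The problem is autonomous, $|z|^{p_0}\lesssim\Phi(z)\lesssim|z|^{q_0}$ for $|z|\ge1$, where $1<p_0\le q_0$, and $\frac1{p_0}-\frac1{q_0}\le\frac1{n-1}$. This bound cannot be relaxed.
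\item[(3)] $\Phi=\sum|z_i|^{p_i(x)}$ and $\A_i=|z_i|^{p_i(x)-2}z_i$, where the functions $p_i:\Omega\to[p,q]$ have modulus of continuity $o(1/|\log r|)$ and
\[
\sup_{x\in\Omega}\Bigl(\sum_i\frac1{p_i(x)}-\frac n{\max_ip_i(x)}\Bigr)<1.
\]
\item[(4)] $\Phi=a(x)G(|z|)+b(x)H(|z|)$, with Young functions $G\prec H$ and a field $\A$ as in \cite[Section 2]{OP}. The coefficients $a,b\ge0$ are bounded, $\inf(a+b)>0$, $a$ is uniformly continuous, $b\in C^{0,\beta}$, and $H\lesssim G+G^{1+\beta/n}$.
\end{enumerate}
\end{corollary}

In case (4), estimate \eqref{estC} holds with $\varsigma=1$. This contains the implication proved in \cite[Theorem 2.3]{OP}, since the solutions considered there are weak solutions by \cite[Lemma 5.2]{OP}. The exponent $\min\{\alpha,\beta\}$ in the gap condition of \cite{OP}, where $a\in C^{0,\alpha}$, is replaced by $\beta$.

\begin{remark}
We claim necessity only in the autonomous case. Condition \eqref{cont} is an anisotropic relative of the pointwise condition (VA1) recalled in \cite{HLO}. It does not cover the mean oscillation conditions which that paper allows for isotropic growth. All our arguments are scalar.
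\end{remark}

\section{Preliminaries}\label{s3}
\subsection{Notations}
Euclidean balls are denoted by $B_r(x)$, and $(g)_E=\fint_Eg\,dx$. We write $\tr_a(t):=\max\{-a,\min\{t,a\}\}$ and, for $g\ge0$,
\[
[g]_\lambda:=g\,\chi_{\{g>\lambda\}},\qquad\text{so that}\quad[g_1+\dots+g_k]_{k\lambda}\le k\sum_i[g_i]_\lambda.
\]
Given $u$, we always write $e:=\Phi(\cdot,Du)$. A bounded set can be covered by finitely many balls $B_\rho(x_i)$ centered in it such that the balls $B_{4\rho}(x_i)$ overlap at most $c(n)$ times. We call this a \emph{standard cover}.

By convexity and \eqref{index}, $\Phi(x,z+\xi)\le2^{q-1}(\Phi(x,z)+\Phi(x,\xi))$. The function $\oP(x,\cdot)$ is convex and satisfies \eqref{index} as well. Moreover
\begin{equation}\label{Kdouble}
2^{1/q}K_\lambda(x)\subset K_{2\lambda}(x)\subset2K_\lambda(x).
\end{equation}
Suppose that $S\in\R^n$ and $f_0\ge0$ satisfy
\begin{equation}\label{S}
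|\langle S,\xi\rangle|\le2L\bigl(f_0+\Phi(x,\xi)\bigr)\qquad\text{for all }\xi\in\R^n.
\end{equation}
Applying this to large and to small multiples of $\xi$ gives Young's inequalities
\begin{equation}\label{young}
|\langle S,\xi\rangle|\le\min\bigl\{\ve f_0+c_\ve\Phi(x,\xi),\ c_\ve f_0+\ve\Phi(x,\xi)\bigr\}\qquad(\ve>0).
\end{equation}
They apply to $S=\A(x,z)$ with $f_0=\Phi(x,z)$. In particular $\A(x,0)=0$.

\subsection{The geometry of a convex body}
Let $K\subset\R^n$ be a convex body, symmetric about the origin, with inradius $t$. Let $\|\cdot\|$ be the norm with unit ball $K$. Let $\|y\|_*=\max_{z\in K}\langle y,z\rangle$ be the dual norm, with unit ball $K^\circ$. Then
\begin{equation}\label{inr}
\|z\|\le|z|/t,\qquad\min_{|y|=1}\|y\|_*=t.
\end{equation}
We measure gradients with $\|\cdot\|$ and distances with $\|\cdot\|_*$. On a convex open set, $\|Dg\|\le a$ means that $g$ is $a$-Lipschitz for $\|\cdot\|_*$. By McShane's theorem such a function extends to $\R^n$ with the same constant. Put
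\[
Q_\varrho(x):=x+\varrho K^\circ,\qquad\M g(x):=\sup_{\varrho>0}\fint_{Q_\varrho(x)}|g|\,dy.
\]
By John's theorem and a linear change of variables, the following hold with $c\equiv c(n)$:
\begin{gather}
c^{-1}\le|K|\,|K^\circ|\le c,\qquad|\{\M g>a\}|\le\frac ca\int_{\R^n}|g|\,dx,\label{weak}\\
\fint_{Q_\varrho}|g-(g)_{Q_\varrho}|\,dy\le c\varrho\fint_{Q_\varrho}\|Dg\|\,dy.\label{poinc}
\end{gather}
Summing \eqref{poinc} over dyadic radii gives
\begin{equation}\label{point}
\fint_{Q_\varrho(x)}|g-g^*(x)|\,dy\le c\varrho\sup_{\varrho'\le\varrho}\fint_{Q_{\varrho'}(x)}\|Dg\|\,dy.
\end{equation}
Here $g^*(x):=\lim_{\varrho\to0}(g)_{Q_\varrho(x)}$ exists whenever the right-hand side is finite. At Lebesgue points $g^*=g$, for every $K$.

\subsection{Frozen balls}
\begin{definition}
A ball $B$ with center $y$ is \emph{$\omega$-frozen at level $\lambda$} if the inequality in the first line of \eqref{cont} holds for all $x\in B$ and $z,\xi\in K_\lambda(y)$.
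\end{definition}

In the autonomous case every ball of $\R^n$ is $0$-frozen at every level.

\begin{lemma}\label{lem:frozen}
Let $B$, with center $y$, be $\frac12$-frozen at level $\lambda$, and let $K=K_\lambda(y)$, $t=t_\lambda(y)$. For $x\in B$ the following hold.
\begin{enumerate}
\item[(1)] $\Phi(x,z)\le2\lambda\|z\|$ for $z\in K$, and $\frac12K\subset K_\lambda(x)\subset2K$.
\item[(2)] $\frac12a^q\lambda\le\oP(x,at)\le2a\lambda$ for $0\le a\le1$.
\item[(3)] $\|z\|\le2+2\bigl([\Phi(x,z)]_\lambda/\lambda\bigr)^{1/p}$.
\item[(4)] If $0<\delta\le\frac12$ and $\kappa=(2\delta)^{1/q}$, then $\|z\|\le\kappa+\kappa[\Phi(x,z)]_{\delta\lambda}/(\delta\lambda)$. In particular $\lambda\|z\|\le\lambda+2\Phi(x,z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $\partial K$ we have $\lambda/2\le\Phi(x,\cdot)\le2\lambda$. With \eqref{index}, this gives (1)--(3). If $\|z\|>\kappa$, then by convexity
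\[
\Phi(x,z)\ge\frac{\|z\|}\kappa\,\Phi\Bigl(x,\frac{\kappa z}{\|z\|}\Bigr)\ge\frac{\|z\|}\kappa\,\delta\lambda>\delta\lambda,
\]
which proves (4).
\end{proof}

\section{Lipschitz truncation and a double obstacle problem}\label{s4}
\noindent In this section $K$ is any symmetric convex body and $\OO\subset\R^n$ is a nonempty open convex set. The set $\OO$ carries the boundary condition; for interior estimates $\OO=\R^n$. We begin with a form of the truncation lemma of \cite{AF}.

\begin{lemma}\label{lem:trunc}
Let $\kappa,r>0$, and let $h\in W^{1,1}(\R^n)$ have compact support, vanish outside $\OO$ and satisfy $|h|\le\kappa r$. Put
\[
U:=\{\M\|Dh\|>5\kappa\},\qquad d(x):=\min\Bigl\{r,\inf_{y\notin U}\|x-y\|_*\Bigr\}.
\]
Then $U$ is open and bounded, and there is a Lipschitz function $h_0$ with $h_0=h$ a.e.\ outside $U$ such that, with $c\equiv c(n)$,
\begin{gather}
|h_0|\le\kappa r,\qquad\|Dh_0\|\le c\kappa,\qquad|h_0|\le c\kappa d\ \text{ outside }\OO,\notag\\
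\fint_{Q_\varrho(x)}|h-h_0|\,dy\le c\kappa\varrho\qquad\text{whenever }\varrho>0\text{ and }\varrho\ge d(x).\label{close}
\end{gather}
\end{lemma}

\begin{proof}
The function $\M\|Dh\|$ is lower semicontinuous and tends to zero at infinity, so $U$ is open and bounded. For $y\notin U$, \eqref{point} gives $\fint_{Q_\varrho(y)}|h-h^*(y)|\le c\kappa\varrho$ for all $\varrho$. If also $y'\notin U$ and $\varrho=\|y-y'\|_*$, then $Q_\varrho(y')\subset Q_{2\varrho}(y)$, and hence $|h^*(y)-h^*(y')|\le c\kappa\varrho$. Extend $h^*$ from $\R^n\setminus U$ by McShane's theorem and apply $\tr_{\kappa r}$. This defines $h_0$.

If $\varrho\ge r$, then \eqref{close} follows from $|h-h_0|\le2\kappa r$. If $d(x)\le\varrho<r$, then $Q_\varrho(x)\subset Q_{2\varrho}(y)$ for some $y\notin U$, and \eqref{close} follows from the estimate at $y$ and the Lipschitz bound.

Finally, let $x\notin\OO$. Then $h$ vanishes on half of $Q_\varrho(x)$. Therefore
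\[
|h_0(x)|\le2\fint_{Q_\varrho(x)}|h-h_0(x)|\,dy\le c\kappa\varrho\qquad\text{for all }\varrho>d(x).\qedhere
\]
\end{proof}

The next lemma is the only regularity result for the operator that we need. Its proof follows the method of \cite{HaS}.

\begin{lemma}\label{lem:obst}
Let $\A_0:\R^n\to\R^n$ be continuous and monotone. Let $\psi_-\le\psi_+$ be Lipschitz functions on $\R^n$ with $\|D\psi_\pm\|\le1$, which coincide outside a bounded set and satisfy $\psi_-\le0\le\psi_+$ outside $\OO$. Put
\[
\mathcal C:=\{\phi\in W^{1,1}_{\loc}(\R^n):\ \psi_-\le\phi\le\psi_+,\ \ \phi=0\text{ outside }\OO\}.
\]
Then there is $w\in\mathcal C$ with $\|Dw\|\le1$ such that
\begin{equation}\label{VI}
\int_{\R^n}\langle\A_0(Dw),D\phi-Dw\rangle\,dx\ge0\qquad\text{for all }\phi\in\mathcal C.
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1: A constrained problem.} The set $\mathcal C_2:=\{\phi\in\mathcal C:\|D\phi\|\le2\}$ contains $\max\{\psi_-,\min\{0,\psi_+\}\}$. Moreover $\mathcal C_2-\psi_-$ is a bounded closed convex subset of $W^{1,2}_0$ of a large ball. For $\tau>0$ the field $\A_\tau(z):=\A_0(z)+\tau z$ is strictly monotone. The variational inequality for a continuous monotone operator on a nonempty bounded closed convex subset of a reflexive space has a solution \cite[Chapter III, Theorem 1.4]{KS}. So there is $w=w_\tau\in\mathcal C_2$ with
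\begin{equation}\label{VItau}
\int\langle\A_\tau(Dw),D\phi-Dw\rangle\,dx\ge0\qquad\text{for all }\phi\in\mathcal C_2.
\end{equation}

\step{Step 2: Affine barriers.} Let $x'\notin\OO$. Choose an affine function $l$ with $l(x')=0$, $l>0$ in $\OO$ and $\|Dl\|=1$. Then $l_+$ is the distance to the half-space $\{l\le0\}$, on which $\psi_-\le0$. Hence $\psi_-\le l_+$, and $\min\{w,l_+\}\in\mathcal C_2$. The function $g=(w-l_+)_+$ has compact support, so \eqref{VItau} gives
\[
\int_{\{g>0\}}\langle\A_\tau(Dw)-\A_\tau(Dl),Dw-Dl\rangle\,dx=\int\langle\A_\tau(Dw),Dg\rangle\,dx\le0.
\]
Thus $g=0$. In the same way $w\ge-l_+$, and so
\begin{equation}\label{bar}
|w(x)|\le\|x-x'\|_*\qquad(x\in\R^n,\ x'\notin\OO).
\end{equation}

\step{Step 3: Translations.} Fix $y\in\R^n$ and let now $g(x):=(w(x+y)-w(x)-\|y\|_*)_+$. By \eqref{bar} and the Lipschitz bounds on $\psi_\pm$, both
\begin{align*}
w+g&=\max\{w,\ w(\cdot+y)-\|y\|_*\},\\
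w-g(\cdot-y)&=\min\{w,\ w(\cdot-y)+\|y\|_*\}
\end{align*}
belong to $\mathcal C_2$. In particular $g$ has compact support. We insert the two functions in \eqref{VItau}, change variables in the second inequality and add. The result is
\[
\int_{\{g>0\}}\langle\A_\tau(Dw(x+y))-\A_\tau(Dw(x)),Dw(x+y)-Dw(x)\rangle\,dx\le0.
\]
Hence $g=0$. As $y$ is arbitrary, $\|Dw_\tau\|\le1$.

\step{Step 4: Removing the constraint.} Along a sequence $\tau\to0$, the functions $w_\tau$ converge uniformly to some $w\in\mathcal C$ with $\|Dw\|\le1$, and the gradients converge weakly$^*$. By monotonicity, \eqref{VItau} remains true with $\A_\tau(D\phi)$ in place of $\A_\tau(Dw_\tau)$. Therefore
\[
\int\langle\A_0(D\phi),D\phi-Dw\rangle\,dx\ge0\qquad\text{for all }\phi\in\mathcal C_2.
\]
If $\phi\in\mathcal C$ is Lipschitz, then $w+a(\phi-w)\in\mathcal C_2$ for small $a>0$. Inserting this function, dividing by $a$ and letting $a\to0$ gives \eqref{VI}. For general $\phi\in\mathcal C$, approximate $\phi-w$ in $W^{1,1}$ by $g_k\in C_0^\infty(\OO)$, which is possible since $\OO$ is convex. The Lipschitz functions $\phi_k=\max\{\psi_-,\min\{w+g_k,\psi_+\}\}$ lie in $\mathcal C$, and $\phi_k-\phi\to0$ in $W^{1,1}$. Since $\A_0(Dw)$ is bounded, \eqref{VI} follows.
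\end{proof}

\section{A level set estimate}\label{s5}
\noindent We work in a ball $B_{3\rho}=B_{3\rho}(x_0)$ on which $\Phi$ and $\A$ are defined, with $\OO$ as in Section~\ref{s4}. Let $u\in W^{1,1}(B_{3\rho})$ vanish outside $\OO$, let $e\in L^1(B_{3\rho})$, and assume that
\begin{equation}\label{weakS}
\int_{B_{3\rho}}\langle\A(x,Du)-S,D\varphi\rangle\,dx=0
\end{equation}
for all $\varphi\in W^{1,1}(B_{3\rho})$ that have compact support, vanish outside $\OO$ and satisfy $\Phi(\cdot,D\varphi)\in L^1$. Here $S(x)$ and $f_0(x)$ are measurable and satisfy \eqref{S}.

\begin{proposition}\label{prop}
There is $T\equiv T(\data)\ge1$ with the following property. For every $m\ge1$ there is $\delta_0\equiv\delta_0(\data,m)\in(0,\frac14]$, and for every $\delta\in(0,\delta_0]$ there are $\omega\in(0,\frac12]$ and $M\ge1$, depending only on $\data$, $m$ and $\delta$, such that the following holds.

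Let $B_{3\rho}$ be $\omega$-frozen at level $\lambda>0$. Let $u_0$ be Lipschitz in $B_{3\rho}$ with $Du_0\in2\kappa K_\lambda(x_0)$ a.e., where $\kappa=(2\delta)^{1/q}$. If $\OO\neq\R^n$, assume that $u_0=0$. Then, with $f:=f_0+\oP(x,|u-u_0|/\rho)$,
\begin{equation}\label{level}
\int_{B_\rho}[e]_{T\lambda}\,dx\le\delta^m\int_{B_{3\rho}}[e]_{\delta\lambda}\,dx+M\int_{B_{3\rho}}[f]_{\lambda/M}\,dx.
\end{equation}
\end{proposition}

\begin{proof}
We may assume $f\in L^1(B_{3\rho})$. We use the geometry of $K=K_\lambda(x_0)$, with inradius $t$, and extend $u_0$ to $\R^n$ with $\|Du_0\|\le2\kappa$. Set
\[
N:=\lceil2q(n+1)(m+2)\rceil,\qquad\sigma:=\kappa^{\frac1{n+1}},\qquad\omega:=\ve:=\sigma^{N/2}\le(2\delta)^{m+2}.
\]
In this proof $c$ depends only on $\data$ and $m$, and $c_\ve\ge1$ also depends on $\ve$. The number $\delta_0$ will be decreased finitely many times. Let $r:=\theta\rho t$, where $0<\theta\le1/(2N+2)$ is fixed in Step 2.

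\step{Step 1: Truncation.} Take $\zeta\in C_0^\infty(B_{3\rho})$ with $0\le\zeta\le1$, $\zeta=1$ on $B_{2\rho}$ and $|D\zeta|\le2/\rho$. Let $h:=\zeta\tr_{\kappa r}(u-u_0)$. By \eqref{inr} and Lemma~\ref{lem:frozen}(4),
\[
\|Dh\|\le\|Du\|+3\kappa\le4\kappa+\kappa\,\frac{[e]_{\delta\lambda}}{\delta\lambda}\qquad\text{in }B_{3\rho}.
\]
Let $U$, $d$, $h_0$ be given by Lemma~\ref{lem:trunc}. By \eqref{weak},
\begin{equation}\label{U}
\lambda|U|\le\frac c\delta\int_{B_{3\rho}}[e]_{\delta\lambda}\,dx.
\end{equation}
Put $v:=u_0+h_0$. If $\delta_0$ is small, then
\begin{equation}\label{v}
\|Dv\|\le\tfrac12,\qquad|v|\le d/4\ \text{ outside }\OO.
\end{equation}
Define
\[
Z:=\{x\in B_{2\rho}:|u-u_0|>\kappa r\},\qquad W:=Z\cup(U\cap B_{2\rho}).
\]
Since $|h_0|\le\kappa r$, we have in $B_{2\rho}$
\begin{equation}\label{hv}
|h-h_0|\le|u-v|,\quad\text{with equality outside }Z.
\end{equation}
In particular $u=v$ and $d=0$ a.e.\ in $B_{2\rho}\setminus W$.

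\step{Step 2: Testing the equation.} Call $\varphi\in W^{1,1}(B_{2\rho})$ \emph{admissible} if it vanishes a.e.\ outside $W\cap\OO$ and
\[
|\varphi|\le|u-u_0|+r,\qquad\Phi(x,D\varphi)\le2^{q+1}(e+\lambda).
\]
All cut-off functions $\eta\in C_0^\infty(B_{2\rho})$ below satisfy $0\le\eta\le1$ and $|D\eta|\le8N/\rho$. For admissible $\varphi$, Lemma~\ref{lem:frozen}(2) gives $\Phi(x,\varphi D\eta)\le c(f+\theta\lambda)$. So $\eta\varphi$ may be used in \eqref{weakS}, and \eqref{young} yields
\begin{align*}
\int\eta\langle\A(x,Du),D\varphi\rangle\,dx&=\int\eta\langle S,D\varphi\rangle\,dx+\int\langle S-\A(x,Du),\varphi D\eta\rangle\,dx\\
&\le\int_W\Bigl(\frac\ve2(e+\lambda)+c_\ve(f+\theta\lambda)\Bigr)dx.
\end{align*}
This constant $c_\ve$ does not depend on $\theta$. We fix $\theta:=\min\{\ve/(2c_\ve),1/(2N+2)\}$ and obtain
\begin{equation}\label{test}
\int\eta\langle\A(x,Du),D\varphi\rangle\,dx\le\E:=\ve\int_W(e+\lambda)\,dx+c_\ve\int_Wf\,dx+\lambda|Z|.
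\end{equation}

\step{Step 3: De Giorgi iteration with variable levels.} For real $j\in[0,N+1]$ let $B^j$ be the ball with center $x_0$ and radius $2\rho-j\rho/(N+1)$. For $j=0,\dots,N$ put
\begin{gather*}
k_j:=\frac14+\frac j{4N},\qquad E_j:=\{x\in B_{2\rho}:|u-v|>k_jd\},\qquad y_j:=\lambda|E_j\cap B^j|,\\
\varphi_j:=(u-v-k_jd)_+-(v-u-k_jd)_+.
\end{gather*}
Up to a null set, $E_j\subset W$. On $E_j$ we have $D\varphi_j=Du-\xi$ with $\xi=Dv\pm k_jDd\in K$. By \eqref{v} and Lemma~\ref{lem:frozen}(1), $\varphi_j$ is admissible. By \eqref{str} and \eqref{young},
\[
\langle\A(x,Du),D\varphi_j\rangle\ge\frac\nu2e-c\lambda\qquad\text{on }E_j.
\]
Using \eqref{test} with $\eta\in C_0^\infty(B^j)$ equal to $1$ on $B^{j+1/2}$, we find
\begin{equation}\label{cacc}
\int_{E_j\cap B^{j+1/2}}(e+\lambda)\,dx\le c\,(y_j+\E).
\end{equation}

Now let $j<N$ and $g:=(|h-h_0|-k_jd)_+$. By \eqref{hv} and Lemma~\ref{lem:frozen}(4),
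\begin{equation}\label{Dg}
\lambda\|Dg\|\le c\,(e+\lambda)\chi_{E_j}\qquad\text{a.e.\ in }B_{2\rho}.
\end{equation}
Almost every $x\in(E_{j+1}\cap B^{j+1})\setminus Z$ is a Lebesgue point of $g$ at which $g(x)>d(x)/(4N)>0$. For such $x$, the set $Q=Q_{\sigma d(x)}(x)$ lies in $B_{\theta\rho}(x)\subset B^{j+1/2}$. By \eqref{close} with $\varrho=d(x)$,
\[
(g)_Q\le c\,\sigma^{-n}\kappa\,d(x)=c\,\sigma d(x).
\]
Hence \eqref{point} gives
\[
\frac{d(x)}{4N}<g(x)\le c\,\sigma d(x)\bigl(1+\M(\|Dg\|\chi_{B^{j+1/2}})(x)\bigr).
\]
If $\delta_0$ is small, the maximal function therefore exceeds $1/(c\sigma)$ at $x$. From \eqref{weak}, \eqref{Dg} and \eqref{cacc} we infer, decreasing $\delta_0$ again, that
\[
y_{j+1}\le\lambda|Z|+c\,\sigma(y_j+\E)\le\sigma^{1/2}y_j+2\E,\qquad\sigma^{1/2}\le\tfrac12.
\]
Thus $y_N\le\ve\lambda|W|+4\E\le5\E$, and \eqref{cacc} gives
\begin{equation}\label{EN}
\int_{E_N\cap B^{N+1/2}}(e+\lambda)\,dx\le c\,\E.
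\end{equation}

\step{Step 4: Comparison with the obstacle problem.} By \eqref{v}, Lemma~\ref{lem:obst} applies to $\psi_\pm:=v\pm d/2$ and $\A_0:=\A(x_0,\cdot)$. Let $w$ be the resulting function. Since $k_N=\frac12$, the function $\tilde u:=u-\varphi_N$ lies between $\psi_-$ and $\psi_+$. It vanishes outside $\OO$. Its gradient equals $Du$ outside $E_N$ and belongs to $K$ on $E_N$. So $\varphi:=\tilde u-w$ satisfies $|\varphi|\le d\le r$ and is admissible.

Take $\eta\in C_0^\infty(B^{N+1/2})$ equal to $1$ on $B^{N+1}=B_\rho$. Then $w+\eta\varphi\in\mathcal C$. Because $Dw\in K$, for all $\xi\in\R^n$ we have
\[
|\langle\A_0(Dw),\xi\rangle|\le2L\lambda\|\xi\|,\qquad|\langle\A(x,Dw)-\A_0(Dw),\xi\rangle|\le\omega\lambda\|\xi\|.
\]
Also $\|\varphi D\eta\|\le c\theta\le c\ve$ and $\lambda\|D\varphi\|\le c(e+\lambda)$. Therefore \eqref{VI} gives
\[
-\int\eta\langle\A(x,Dw),D\varphi\rangle\,dx\le\int_W\bigl(2L\lambda\|\varphi D\eta\|+\omega\lambda\|D\varphi\|\bigr)dx\le c\,\E.
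\]
Adding \eqref{test}, we arrive at
\[
\int\eta\,\langle\A(x,Du)-\A(x,Dw),D\tilde u-Dw\rangle\,dx\le c\,\E.
\]
On $E_N$ the scalar product is at most $c(e+\lambda)$ in absolute value, so this part is controlled by \eqref{EN}. Outside $E_N$ the scalar product is nonnegative by monotonicity. There, by \eqref{str} and \eqref{young}, it is also at least $\frac\nu2e-c(\data)\lambda$. This is at least $\frac\nu4e$ when $e>T\lambda$, for a suitable $T\equiv T(\data)$. Using \eqref{EN} once more, we obtain
\begin{equation}\label{almost}
\int_{B_\rho}[e]_{T\lambda}\,dx\le c\,\E.
\end{equation}

\step{Step 5: Conclusion.} Let $M':=\max\{c_\ve/\ve,\,2(\kappa\theta)^{-q}\}$. By Lemma~\ref{lem:frozen}(2) we have $f>\lambda/M'$ on $Z$, so that $\lambda|Z|\le M'\int_{B_{3\rho}}[f]_{\lambda/M'}\,dx$. In the definition of $\E$ we use $e\le[e]_{\delta\lambda}+\lambda$ and $f\le[f]_{\lambda/M'}+\lambda/M'$, and then \eqref{U}. With all integrals taken over $B_{3\rho}$,
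\begin{align*}
\E&\le\ve\int[e]_{\delta\lambda}\,dx+3\ve\lambda|U|+4\lambda|Z|+c_\ve\int[f]_{\lambda/M'}\,dx\\
&\le\frac{c\ve}\delta\int[e]_{\delta\lambda}\,dx+5M'\int[f]_{\lambda/M'}\,dx.
\end{align*}
Since $\ve/\delta\le c\,\delta^{m+1}$, \eqref{almost} implies \eqref{level} with $M=cM'$, if $\delta_0$ is small.
\end{proof}

\section{A Sobolev-Poincar\'e inequality on level sets}\label{s6}
\noindent Under \eqref{gapx}, the function $u_0$ in Proposition~\ref{prop} can be chosen so that the lower order term is absorbed. The equation plays no role in this section.

\begin{lemma}\label{lem:SP}
Assume \eqref{gapx} and \eqref{cont}, and let $\tau_0,\lambda_*$ correspond to some $\omega\le\frac12$. For every $\ve\in(0,1)$ there is $\mu\equiv\mu(n,q,\ve)>0$ with the following property. Let $0<\delta\le\frac12$, $\kappa=(2\delta)^{1/q}$, $0<\tau\le\tau_0/4$, $\lambda\ge\lambda_*$ and $\rho=\tau\ell(\lambda)$. Let $B_{4\rho}=B_{4\rho}(x_0)\Subset\Omega$, and let $u\in W^{1,1}(B_{4\rho})$ satisfy
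\begin{equation}\label{small}
\int_{B_{4\rho}}[e]_{\delta\lambda}\,dx\le\delta\mu\tau^n.
\end{equation}
Then there is a Lipschitz function $u_0$ on $B_{3\rho}$ with $Du_0\in2\kappa K_\lambda(x_0)$ and
\[
\int_{B_{3\rho}}\Bigl[\oP\Bigl(x,\frac{|u-u_0|}\rho\Bigr)\Bigr]_{\ve\lambda}dx\le c(n,p)\,\ve\int_{B_{4\rho}}[e]_\lambda\,dx.
\]
\end{lemma}

\begin{proof}
\textbf{Step 1: Averages at each level.} For $\Lambda\ge\lambda$ put $\rho_\Lambda:=\tau\ell(\Lambda)\le\rho$. Every ball of radius $\rho_\Lambda$ centered in $B_{3\rho}$ lies in $B_{4\rho}$ and is $\frac12$-frozen at level $\Lambda$. The ball $B_{4\rho}$ is $\frac12$-frozen at level $\lambda$.

For $x\in B_{3\rho}$ let $\|\cdot\|_{x,\Lambda}$ be the norm of $K_\Lambda(x)$. Let $P_\Lambda(x):=r_\Lambda(x)K_\Lambda(x)^\circ$, where $r_\Lambda(x)$ is chosen so that $|P_\Lambda(x)|=\mu\tau^n/\Lambda$. By \eqref{weak} and \eqref{gapx},
\begin{equation}\label{rL}
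r_\Lambda(x)\le c\,\mu^{1/n}\rho_\Lambda\,t_\Lambda(x).
\end{equation}
By \eqref{inr}, $4P_\Lambda(x)\subset B_{\rho_\Lambda/2}(0)$ if $\mu$ is small. Define
\[
u_0(x):=(u)_{x+P_\lambda(x_0)},\qquad u_\Lambda(x):=(u)_{x+P_\Lambda(x)}.
\]
Since $Du_0(x)=(Du)_{x+P_\lambda(x_0)}$, Lemma~\ref{lem:frozen}(4) and \eqref{small} give $\|Du_0\|_{x_0,\lambda}\le2\kappa$. In the same way
\[
\fint_{x+4P_\Lambda(x)}\|Du\|_{x,\Lambda}\,dy\le2.
\]

If $\frac12K\subset K'\subset2K$ and $|r'(K')^\circ|\le|rK^\circ|$, then $r'\le2r$ and $r'(K')^\circ\subset4rK^\circ$. By \eqref{Kdouble} and Lemma~\ref{lem:frozen}(1), this gives $P_{2\Lambda}(x)\subset4P_\Lambda(x)$ and $P_\lambda(x_0)\subset4P_\lambda(x)$. The volumes in these inclusions are comparable. So \eqref{poinc} yields
\begin{equation}\label{chain}
|u_{2\Lambda}(x)-u_\Lambda(x)|\le c\,r_\Lambda(x),\qquad|u_\lambda(x)-u_0(x)|\le c\,r_\lambda(x).
\end{equation}

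\step{Step 2: A pointwise bound.} Let $\Lambda=2^j\lambda$ with $j\ge0$, and put
\[
h_\Lambda:=\bigl([e]_\Lambda/\Lambda\bigr)^{1/p},\qquad m_\Lambda(x):=\sup_{0<a\le1}\fint_{x+aP_\Lambda(x)}h_\Lambda\,dy.
\]
At Lebesgue points of $u$, \eqref{point} and Lemma~\ref{lem:frozen}(3) give $|u-u_\Lambda|\le c\,r_\Lambda(1+m_\Lambda)$. We add the inequalities \eqref{chain} for the lower levels. Using \eqref{rL} and the geometric growth $t_{2\Lambda}\ge2^{1/q}t_\Lambda$, we get
\[
|u-u_0|\le c(n,q)\,\mu^{1/n}\rho\,t_\Lambda(x)\,(1+m_\Lambda).
\]
Fix $\mu$ so that $2c(n,q)\mu^{1/n}\le\ve$, and write $g:=\oP(x,|u-u_0|/\rho)$. Then $g\le\ve\Lambda$ at every Lebesgue point where $m_\Lambda\le1$.

\step{Step 3: Summation.} Take a standard cover of $B_{3\rho}$ by balls $B_{\rho_\Lambda/2}(x_i)$. On the $i$-th ball, Lemma~\ref{lem:frozen}(1) shows that $m_\Lambda\le4^n\M_i(h_\Lambda\chi_{B_{\rho_\Lambda}(x_i)})$, where $\M_i$ is the maximal operator of $K_\Lambda(x_i)$. By \eqref{weak},
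\[
|\{x\in B_{3\rho}:g>\ve\Lambda\}|\le c\int_{B_{4\rho}}h_\Lambda\,dx.
\]
Multiply by $2\ve\Lambda$ and sum over $\Lambda=2^j\lambda$. As $p>1$,
\[
\int_{B_{3\rho}}[g]_{\ve\lambda}\,dx\le c\,\ve\int_{B_{4\rho}}e^{1/p}\sum_{j\ge0:\,2^j\lambda<e}(2^j\lambda)^{1-1/p}\,dx\le c\,\ve\int_{B_{4\rho}}[e]_\lambda\,dx.\qedhere
\]
\end{proof}

\section{Proofs of the main results: integration over levels and a counterexample}\label{s7}
\noindent Let $\Theta\in\N$, $s=s(\Theta)$ and $\vartheta(t):=\Theta(t)/t$. By \eqref{Theta}, $\vartheta$ is continuous and increasing, $\vartheta(0^+)=0$, and
\begin{equation}\label{vt}
a^{1/s}\vartheta(t)\le\vartheta(at)\le a^s\vartheta(t)\qquad(a\ge1).
\end{equation}
Let $c_0\equiv c_0(n)$ be twice the overlap bound of a standard cover. In the first two subsections we use Proposition~\ref{prop} with $m=s+1$ and with $\delta\le\delta_0$ fixed so that
\begin{equation}\label{delta}
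c_0\,\delta^m(T/\delta)^s=c_0T^s\delta\le\tfrac12.
\end{equation}
Then $\delta$, $\omega$ and $M$ depend only on $\data$ and $s$.

\subsection{Proof of Theorem~\ref{thmB}}
In both parts we may assume that the right-hand side is finite.

\step{Step 1: The local estimate.} Let $R\le R'<R''\le2R$ and $\rho=(R''-R')/3$. Apply Proposition~\ref{prop} on a standard cover of $B_{R'}$, with $\OO=\R^n$, $S=\B(x,F)$, $f_0=\Phi(F)$ and the constant $u_0$. For all $\lambda>0$ this gives
\[
\int_{B_{R'}}[e]_{T\lambda}\,dx\le c_0\delta^m\int_{B_{R''}}[e]_{\delta\lambda}\,dx+c_0M\int_{B_{2R}}[(R/\rho)^qf_1]_{\lambda/M}\,dx,
\]
where $f_1:=\Phi(F)+\oP(|u-u_0|/R)$. The function $\vartheta_k:=\min\{\vartheta,k\}$ satisfies the upper bound in \eqref{vt}, and
\[
\int_0^\infty[g]_{a\lambda}\,d\vartheta_k(\lambda)=g\,\vartheta_k(g/a)\qquad(a>0).
\]
Integrating with respect to $d\vartheta_k$ and using \eqref{delta}, we obtain
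\[
\int_{B_{R'}}e\,\vartheta_k(e)\,dx\le\frac12\int_{B_{R''}}e\,\vartheta_k(e)\,dx+c\Bigl(\frac R{R''-R'}\Bigr)^{q(s+1)}\int_{B_{2R}}\Theta(f_1)\,dx.
\]
All terms are finite. The iteration lemma \cite[Lemma 6.1]{Giu} removes the first term on the right and gives $\int_{B_R}e\,\vartheta_k(e)\,dx\le c\int_{B_{2R}}\Theta(f_1)\,dx$. Letting $k\to\infty$ proves (i).

\step{Step 2: The global estimate.} Extend $u$, $F$ and $\B(x,F)$ by zero, and note that $\Phi(F)\in L^1_{\loc}(\R^n)$. The equation holds for every $\varphi\in W^{1,1}(\R^n)$ with compact support and finite energy that vanishes outside $\Omega$. Indeed, fix $\bar x\in\Omega$. For $a>1$ the functions $\varphi(\bar x+a(x-\bar x))$ have compact support in $\Omega$. As $a\downarrow1$ they converge to $\varphi$ in $W^{1,1}$ with equi-integrable energy densities, so Vitali's theorem applies.

For $J>0$, the function $\tr_J(u)$ therefore satisfies \eqref{weakS} in every ball, with $\OO=\Omega$ and
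\[
S=\B(x,F)-\A(Du)\chi_{\{|u|\ge J\}},\qquad f_0=\Phi(F)+e\,\chi_{\{|u|\ge J\}}.
\]
Apply Proposition~\ref{prop} in $B_{3\rho}(0)$ with $u_0=0$, taking $\rho$ so large that $\oP(J/\rho)\le\lambda/(3M)$. Then
\[
[f]_{\lambda/M}\le3[\Phi(F)]_{\lambda/(3M)}+3e\,\chi_{\{|u|\ge J\}}.
\]
Let $\rho\to\infty$ and then $J\to\infty$. Since $e\in L^1(\Omega)$, we get
\[
\int_\Omega[e]_{T\lambda}\,dx\le\delta^m\int_\Omega[e]_{\delta\lambda}\,dx+3M\int_\Omega[\Phi(F)]_{\lambda/(3M)}\,dx.
\]
Integrate with respect to $d\vartheta_k$, absorb the first term on the right by \eqref{delta}, and let $k\to\infty$. This proves (ii).\qed

\subsection{Proof of Theorem~\ref{thmC}}
Let $B_{2R}\Subset\Omega$, $f_0=\Phi(\cdot,F)$ and $I:=\int_{B_{2R}}\Theta(f_0)\,dx<\infty$. Let $\tau_0,\lambda_*$ correspond to $\omega$ in \eqref{cont}. Choose $\ve\le1/(2M)$ with $2Mc(n,p)\ve\le\delta^m$, where $c(n,p)$ is the constant of Lemma~\ref{lem:SP}. Let $\mu$ be given by that lemma.

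\step{Step 1: One level.} Let $R\le R'<R''\le2R$ and $\lambda\ge\lambda_*$, and put
\[
\tau:=\tfrac14\min\{\tau_0,(R''-R')/\ell(\lambda)\}.
\]
Suppose that $\int_{B_{R''}}[e]_{\delta\lambda}\,dx\le\delta\mu\tau^n$. Take a standard cover of $B_{R'}$ by balls of radius $\rho=\tau\ell(\lambda)$. On each of them apply Proposition~\ref{prop}, with $\OO=\R^n$ and $u_0$ from Lemma~\ref{lem:SP}. Summing, we obtain
\begin{equation}\label{one}
\int_{B_{R'}}[e]_{T\lambda}\,dx\le c_0\delta^m\int_{B_{R''}}[e]_{\delta\lambda}\,dx+c_0M\int_{B_{2R}}[f_0]_{\lambda/(2M)}\,dx.
\end{equation}

\step{Step 2: Iteration.} Let $a:=T/\delta$. With $b\in(0,1)$ and $\lambda_0\ge\lambda_*$ to be chosen, set
\[
\lambda_j:=a^j\lambda_0,\qquad R_j:=R(1+b^j),\qquad\Gamma_j:=\int_{B_{R_j}}[e]_{\delta\lambda_j}\,dx.
\]
Put $c_*:=4^{-n}\delta\mu\min\{\tau_0,1-b\}^n$. Step 1 applies to $R_{j+1}$, $R_j$ and $\lambda_j$ as soon as
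\begin{equation}\label{smallj}
\Gamma_j\le c_*\min\bigl\{1,\ Rb^j/\ell(\lambda_j)\bigr\}^n.
\end{equation}
In that case \eqref{one}, \eqref{vt} and \eqref{delta} give
\[
\vartheta(\lambda_{j+1})\Gamma_{j+1}\le\tfrac12\vartheta(\lambda_j)\Gamma_j+c\,\vartheta(\lambda_j)\int_{B_{2R}}[f_0]_{\lambda_j/(2M)}\,dx.
\]
Since $\vartheta(\lambda_j)$ grows geometrically, $\sum_j\vartheta(\lambda_j)[f_0]_{\lambda_j/(2M)}\le c\,\Theta(f_0)$. Hence, if \eqref{smallj} holds for all $j<k$, then
\begin{equation}\label{sum}
\sum_{j=0}^k\vartheta(\lambda_j)\Gamma_j\le2\vartheta(\lambda_0)\Gamma_0+cI.
\end{equation}
If \eqref{smallj} holds for all $j$, we split $B_R$ at the levels $\delta\lambda_j$ of $e$ and obtain
\begin{equation}\label{final}
\begin{aligned}
\int_{B_R}\Theta(e)\,dx&\le|B_R|\,\Theta(\lambda_0)+\sum_{j\ge0}\vartheta(\lambda_{j+1})\Gamma_j\\
&\le|B_R|\,\Theta(\lambda_0)+c\,\vartheta(\lambda_0)\int_{B_{2R}}e\,dx+cI.
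\end{aligned}
\end{equation}

\step{Step 3: Choice of the parameters.} In general take $b=a^{-1/(ns)}$. As $\lambda_0\to\infty$, we have $\Gamma_0\to0$ and $\vartheta(\lambda_0)\to\infty$. So we can choose $\lambda_0$ with
\[
2\Gamma_0+cI/\vartheta(\lambda_0)\le c_*\min\{1,R/\ell(1)\}^n.
\]
If \eqref{smallj} holds for all $j<k$, then \eqref{sum} and \eqref{vt} give $\Gamma_k\le c_*b^{nk}\min\{1,R/\ell(1)\}^n$. This implies \eqref{smallj} for $j=k$. By induction \eqref{final} holds, and \eqref{CZ} follows.

If $\ell(\lambda)=\ell_0\lambda^{-\varsigma/n}$, take instead $b=a^{-\varsigma/n}$. The right-hand side of \eqref{smallj} is then $c_*\min\{1,R^n\lambda_0^\varsigma/\ell_0^n\}$ for every $j$. If $\int_{B_{2R}}e\,dx\le c_*$, then \eqref{smallj} holds for all $j$ with $\lambda_0=c\,(1+\fint_{B_{2R}}e\,dx)^{1/\varsigma}$ and $c$ large. Now \eqref{final} gives \eqref{estC}.\qed

\subsection{Proof of Theorem~\ref{thmA}}
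Part (i) is Theorem~\ref{thmC} with a constant function $\ell$. For (ii), assume that \eqref{gap} fails. The boundary datum will be large on many thin tubes that have small total energy, and we show that the solution remains large on each tube. Balls are centered at the origin, and $\|\cdot\|_j$ is the norm of $K_{2^j}$. A constant $C_0\equiv C_0(\data)$ is fixed in Step 3.

\step{Step 1: The tubes.} By \eqref{Kdouble}, the quotient in \eqref{gap} is unbounded along $\lambda=2^j$, and $t_\lambda\to\infty$. So for each integer $k\ge1$ we can choose an integer $j_k>k^2$ such that $h_k:=C_0t_{2^{j_k}}$ satisfies
\[
2^{j_k}\,|h_kK_{2^{j_k}}^\circ|\le2^{-k},\qquad B_2\subset h_kK_{2^{k^2}}^\circ.
\]
We suppress $k$ in the rest of the notation. For $k^2\le j\le j_k$ let $P^j:=B_2\cap h_kK_{2^j}^\circ$. Then
\[
P^{k^2}=B_2,\qquad\tfrac12P^j\subset P^{j+1}\subset P^j.
\]
Let $j=i$ minimize $2^j|P^j|$ in this range. The minimum is at most $2^{-k}$. Hence $N:=\lceil2^{-k-i}/|P^i|\rceil$ satisfies
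\begin{equation}\label{count}
N\,2^i|P^i|\le2^{1-k},\qquad N|P^j|\ge2^{-k-j}\quad(k^2\le j\le j_k).
\end{equation}

Given points $x_1,\dots,x_N\in B_{1/4}$, let $n_j$ be the number of pairs $(a,b)$ with $x_a-x_b\in P^j$. For independent uniformly distributed points, the expectation of $n_j$ is at most
\[
N+cN^2|P^j|\le c\,2^{k+j}N^2|P^j|.
\]
Since $\sum j^{-2}<\infty$, Markov's inequality lets us fix the points so that
\begin{equation}\label{pairs}
n_j\le c\,j^22^{k+j}N^2|P^j|\qquad(k^2\le j\le j_k).
\end{equation}

\step{Step 2: The solution.} On $B_1$ consider the cones
\[
g_{k,a}(x):=\bigl(h_k-\|x-x_a\|_{i,*}\bigr)_+,\qquad1\le a\le N.
\]
Each of them vanishes outside $x_a+P^i$ and satisfies $\Phi(Dg_{k,a})\le2^i$. Let $g$ be the supremum of all $g_{k,a}$ with $k\ge k_0$. By \eqref{count}, the energies of these cones sum to at most $2$. If $k_0$ is large, their supports fill at most half of $B_1$. So the finite maxima are bounded in $W^{1,p}(B_1)$. Thus $g\in W^{1,p}(B_1)$, and $\Phi(Dg)\in L^1(B_1)$ by lower semicontinuity.

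Let $X:=\{\varphi\in W^{1,1}_0(B_1):\Phi(D\varphi)\in L^1(B_1)\}$, with the Luxemburg norm of $D\varphi$. By \eqref{index}, both $\Phi$ and its conjugate satisfy $\Delta_2$, so $X$ is a reflexive Banach space \cite[Chapter 3]{CGSW}. By \eqref{str} and \eqref{young}, the operator $\varphi\mapsto-\dv\A(Dg+D\varphi)$ from $X$ to $X^*$ is monotone, hemicontinuous and coercive. The Minty-Browder theorem gives $u\in g+X$ with
\[
\int_{B_1}\langle\A(Du),D\varphi\rangle\,dx=0\qquad\text{for all }\varphi\in X.
\]
Since $g\ge0$, we may test with $\min\{u,0\}$ and find that $u\ge0$.

\step{Step 3: The solution is large on each tube.} Let $\varphi:=(g_{k,a}-u)_+$. Then $0\le\varphi\le(g-u)_+$, so $\varphi\in X$. Also $\varphi$ vanishes outside $x_a+P^i$. Testing with $\varphi$ and using \eqref{str} and \eqref{young} gives $\int_{\{\varphi>0\}}e\,dx\le c\,2^i|P^i|$. By Lemma~\ref{lem:frozen}(4), $\int_{B_1}\|D\varphi\|_i\,dx\le c|P^i|$.

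By \eqref{inr} there is a unit vector $y$ with $\|y\|_{i,*}=t_{2^i}\le h_k/C_0$. Integrating along lines parallel to $y$, we get
\[
\int_{B_1}\varphi\,dx\le2\int_{B_1}|\langle D\varphi,y\rangle|\,dx\le\frac{c_1h_k}{C_0}|P^i|,
\]
where $c_1\equiv c_1(\data)$ does not depend on $C_0$. We fix $C_0:=4^{n+1}c_1$.

Put $V_a^j:=x_a+\frac14P^j\subset B_{3/4}$. On $V_a^i$ we have $g_{k,a}\ge\frac34h_k$. As $u\ge g_{k,a}-\varphi$, it follows that
\begin{equation}\label{large}
(u)_{V_a^i}\ge h_k/2.
\end{equation}
Since $h_k\to\infty$, the solution is unbounded in $B_{3/4}$.

\step{Step 4: No higher integrability.} Suppose that $I:=\int_{B_{3/4}}e^\gamma\,dx<\infty$ for some $\gamma=1+2\ve>1$. Put
\[
Y_a^j:=\fint_{V_a^j}(2^{-j}e)^\gamma\,dx.
\]
We apply \eqref{poinc} with $K=(P^j)^\circ$, whose norm is at most $h_k\|\cdot\|_j$. By \eqref{index}, $\|Du\|_j\le(2^{-j}e)^{1/p}+(2^{-j}e)^{1/q}$. So Jensen's inequality gives
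\[
\bigl|(u)_{V_a^{j+1}}-(u)_{V_a^j}\bigr|\le c\,h_k\Bigl((Y_a^j)^{\frac1{p\gamma}}+(Y_a^j)^{\frac1{q\gamma}}\Bigr).
\]
The set $V_a^{k^2}$ is a ball of radius $\frac12$, so the mean of $u$ on it is bounded independently of $k$. By \eqref{large}, for large $k$ the differences above, for $k^2\le j<i$, add up to at least $h_k/4$. This is impossible if $Y_a^j\le2^{-\ve j}$ for all these $j$ and $k$ is large. Hence, for large $k$,
\begin{equation}\label{each}
1\le\sum_{j=k^2}^{i}\bigl(2^{\ve j}Y_a^j\bigr)^{1/2}\qquad\text{for every }a=1,\dots,N.
\end{equation}

Let $n_a^j$ be the number of indices $b$ for which $V_b^j$ meets $V_a^j$. Then $\sum_an_a^j\le n_j$ and $\sum_a\chi_{V_a^j}/n_a^j\le1$. By the Cauchy-Schwarz inequality and \eqref{pairs},
\begin{align*}
\sum_a(Y_a^j)^{1/2}&\le\Bigl(n_j\sum_a\frac{Y_a^j}{n_a^j}\Bigr)^{1/2}\le\Bigl(\frac{4^nn_j2^{-j\gamma}I}{|P^j|}\Bigr)^{1/2}\\
&\le cN\,2^{k/2}j\,2^{-\ve j}I^{1/2}.
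\end{align*}
Averaging \eqref{each} over $a$, we conclude that
\[
1\le c\,I^{1/2}\,2^{k/2}\sum_{j\ge k^2}j\,2^{-\ve j/2}.
\]
The right-hand side tends to zero as $k\to\infty$, a contradiction. Finally, every $\Theta\in\N$ satisfies $\Theta(t)\ge\Theta(1)t^{1+1/s}$ for $t\ge1$. So \eqref{CZ} fails with $F=0$.\qed

\subsection{Proof of Corollary~\ref{cor}}
Case (1) is Theorem~\ref{thmA} together with Remark~\ref{rem:ortho}.

In case (2), let $\lambda\ge1$. The set $K_\lambda$ lies in a slab of width $2t_\lambda$ and in a ball of radius $c\lambda^{1/p_0}$, and $t_\lambda\ge\lambda^{1/q_0}/c$. Hence
\[
\frac{|K_\lambda|}{\lambda t_\lambda^n}\le c\,\lambda^{(n-1)(1/p_0-1/q_0)-1}\le c.
\]
Sharpness follows from (1) with $p_1=\dots=p_{n-1}=p_0$ and $p_n=q_0$.

In case (3), \eqref{gapx} holds with $\ell(\lambda)=\ell_0\lambda^{-\varsigma/n}$, where $1-\varsigma$ is the supremum in the statement. For $z,\xi\in K_\lambda(y)$ we have $|z_i|,|\xi_i|\le\lambda^{1/p_i(y)}$. Treating $|z_i|\ge1$ and $|z_i|<1$ separately, we bound the left-hand side of \eqref{cont} by
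\[
2\lambda\sum_i\bigl(\lambda^{|p_i(x)-p_i(y)|}-1\bigr)+2n\lambda^{1/p}.
\]
This is $o(\lambda)$, uniformly for $|x-y|\le\ell(\lambda)$. So Theorem~\ref{thmC} applies.

In case (4), the assumptions of \cite{OP} on $G$ and $H$ imply \eqref{index}, and the structure conditions there imply \eqref{str}. The sets $K_\lambda(x)$ are balls, so \eqref{gapx} holds with $\ell(\lambda)=c(n)\lambda^{-1/n}$. Let $\lambda\ge1$ and $t=t_\lambda(y)$. Since $G\le c(H+1)$ and $\inf(a+b)>0$, we have $G(t)\le c\lambda$, and therefore $H(t)\le c\lambda^{1+\beta/n}$. For $|x-y|\le\tau_0\ell(\lambda)$, the left-hand side of \eqref{cont} is then at most
\[
c|a(x)-a(y)|\,G(t)+c|b(x)-b(y)|\,H(t)\le c\bigl(|a(x)-a(y)|+\tau_0^\beta\bigr)\lambda.
\]
This is at most $\omega\lambda$ if $\tau_0$ is small, and Theorem~\ref{thmC} applies with $\varsigma=1$.\qed

\end{document}
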